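\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\BiCol}{\textup{\textsc{BiCol}}}
\newcommand{\BiPHP}{\textup{\textsc{BiPHP}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\cC}{\mathcal{C}}

\title{Tight Communication Bounds for Collision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the two-party \emph{Collision problem}, Alice and Bob each hold half of the bits of every entry of a list in $[N]^N$, and must tell $1$-to-$1$ lists from $2$-to-$1$ lists. We determine its communication complexity up to constant factors: it is $\Theta(N^{1/4}\log N)$ for randomised protocols and $\Theta(N^{1/6}\log N)$ for quantum protocols. This improves the $\Omega(N^{1/12})$ bound of G\"o\"os and Jain (RANDOM 2022) and proves their conjecture with no logarithmic loss. The same tight bounds hold for the weak bit-pigeonhole search problem.
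\end{abstract}

\section{Introduction}

\paragraph{Collision problem}
Let $N=m^2$, where $m$ is a power of two. In the problem $\BiCol_N$, Alice is given $x\in[m]^N$ and Bob is given $y\in[m]^N$. They are promised that the list of pairs $(x_1,y_1),\dots,(x_N,y_N)$ is one of the following, and they must decide which.
\begin{itemize}
\item It is \emph{1--1}: no pair is repeated.
\item It is \emph{2--1}: each pair that occurs does so exactly twice.
\end{itemize}
G\"o\"os and Jain~\cite{GJ} introduced this two-party form of the classic query problem~\cite{BHT,AS,Kut}. Protocols may use any number of rounds and err with probability $1/3$.

\paragraph{Upper bounds}
If some label occurs more than $m$ times in $x$, the list is 2--1. Otherwise Alice picks a label and considers its $m$ positions. Bob's labels at these positions form a Collision instance of length $m$, which Alice can query at a cost of $O(\log N)$ bits or qubits per query~\cite{BCW}. Birthday sampling gives the randomised protocol of cost $O(N^{1/4}\log N)$ from~\cite{GJ}. The algorithm of Brassard, H{\o}yer and Tapp~\cite{BHT} gives a quantum protocol of cost $O(N^{1/6}\log N)$ that needs no entanglement.

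\paragraph{Lower bounds}
G\"o\"os and Jain proved an $\Omega(N^{1/12})$ lower bound in both models. They conjectured that their randomised protocol is optimal up to logarithmic factors. We show that both protocols are optimal up to constant factors.

\begin{theorem}\label{thm:main}
$\BiCol_N$ has randomised communication complexity $\Theta(N^{1/4}\log N)$ and quantum communication complexity $\Theta(N^{1/6}\log N)$. The lower bounds allow public coins and shared entanglement, respectively.
\end{theorem}

Uneven splits follow. Suppose the party with fewer bits holds $\log m'=\Omega(\log N)$ bits of each entry. Then the complexities are $\Theta(m'^{1/2}\log N)$ and $\Theta(m'^{1/3}\log N)$. For the upper bounds, the other party plays Alice. For the lower bounds, repeat each entry of an evenly split instance once for every value of the surplus bits.

\subsection{Application}

\paragraph{Bit-pigeonhole principle}
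In the search problem $\BiPHP^{2N}_N$, the inputs are $x,y\in[m]^{2N}$, and the players must output $i\ne j$ with $(x_i,y_i)=(x_j,y_j)$. Its study goes back to work of Itsykson and Riazanov~\cite{IR} in proof complexity.

\begin{theorem}\label{thm:search}
$\BiPHP^{2N}_N$ has randomised communication complexity $\Theta(N^{1/4}\log N)$ and quantum communication complexity $\Theta(N^{1/6}\log N)$.
\end{theorem}

The closest work since~\cite{GJ} concerns this search problem. Yang and Zhang~\cite{YZ} proved a randomised lower bound of order $N^{1/4}$ on uniformly random inputs, which identified the exponent. Beame and Whitmeyer~\cite{BW} treated more players. Gao, Liu, Yang and Zhang~\cite{GLYZ} proved $\Omega(N^{1/4})$ for \emph{one-way} quantum protocols. To our knowledge, the best published two-way quantum bound for either problem was still $\Omega(N^{1/12})$.

\subsection{Techniques}

The proof in~\cite{GJ} composes Collision with a gadget. We instead work with the $m\times m$ \emph{table} that counts the occurrences of each pair. A random input with a given table correlates Alice's and Bob's strings, and we bound this correlation level by level (Section~\ref{sec:levels}).

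In the quantum case we follow the plan of Razborov~\cite{Raz} and Sherstov~\cite{She}, and approximate the acceptance probability by a polynomial. On tables that are strong expanders, a protocol of cost $c$ yields degree only $O(1+c/\log m)$. We construct a Latin square in which every large set of symbols forms such an expander. Kutin's argument~\cite{Kut} then applies.

In the randomised case we prove a corruption bound. As in~\cite{GLMWZ,YZ}, we split a rectangle into pieces that fix a few positions and are \emph{global} on the others. To charge $\Omega(\log m)$ bits for each fixed position, we must let restrictions increase densities by a factor $m^{\delta}$ per position. The level inequality of Keller, Lifshitz and Marcus~\cite{KLM} is then too weak by a polynomial factor. Our main new ingredient, Lemma~\ref{lem:diag}, gains a polynomial factor on the part of a global function that records which labels are equal. Its proof uses Bourgain's symmetrisation~\cite{Bou} and a fourth-moment argument in the style of O'Donnell and Zhao~\cite{Zha}; see also~\cite{Hop}.

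\section{Tables and levels}\label{sec:levels}

Throughout, $m$ is sufficiently large, and $C$ is an absolute constant whose value may change between occurrences. We let $K$ be the power of two in $[m^{1/100},2m^{1/100})$, write $J$ for the all-ones matrix, and put $(n)_w=n(n-1)\cdots(n-w+1)$. Unmarked norms are $L^2$ norms for functions and spectral norms for matrices and bilinear forms. We assume the basic representation theory of $S_n$~\cite{Sag}.

\begin{definition}[Table]
A \emph{table} $T$ is an $m\times m$ matrix of nonnegative integers whose row and column sums lie in $[m/2,m]$. It is \emph{regular} if all these sums equal $m$. It is \emph{linked} if every two rows $a\neq a'$ have at least $m/100$ columns $b$ with $T_{ab},T_{a'b}\ge1$.
\end{definition}

Place $T_{ab}$ \emph{items} in cell $(a,b)$, and let $n$ be the total number of items. Draw a uniform bijection $\pi$ from the \emph{positions} $[n]$ to the items, and let $(x_j,y_j)$ be the cell of $\pi(j)$. We write $\E_T$ for the expectation over this input. The string $x$ is uniform on the set $X$ of strings whose label counts are the row sums. Let $p$ be the law of $x_1$, and define $Y$ and $q$ likewise for Bob.

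Functions of $\pi$ form the regular representation of $S_n$. The \emph{level-$w$ part} $f^{=w}$ is the sum of the isotypic components of $f$ whose shape $\lambda$ has $\lambda_1=n-w$. This projection is a linear combination of permutations of positions. It therefore acts on functions on $X$, and on functions on $Y$, without further reference to $T$. For $f\colon X\to\mathbb R$ and $g\colon Y\to\mathbb R$, orthogonality gives
\[
\E_T[fg]=\E f\cdot\E g+\sum_{w\ge1}\E_T[f^{=w}g^{=w}].
\]
Let $\gamma_w(T)\le1$ be the least $\gamma$ such that $|\E_T[f^{=w}g^{=w}]|\le\gamma\|f^{=w}\|\|g^{=w}\|$ for all $f$ and $g$.

Let $L^2_0(p)$ be the space of mean-zero functions of one label, and let $\Pi$ be the projection onto it. Elements of $L^2_0(p)^{\otimes w}$ are called \emph{degenerate}. For a set $S$ of $w$ positions, put
\[
f_S(a)=\E[f\mid x_S=a],\qquad F_S=\Pi^{\otimes w}f_S .
\]

To handle sampling without replacement, give each item $e$ an independent weight $\xi_e=2\exp(i\vartheta)$, where $\vartheta$ has density $(1+\cos\vartheta)/2\pi$. Then $\E\xi_e=1$ and $\E\xi_e^k=0$ for all $k\ge2$. Writing $(a_e,b_e)$ for the cell of $e$, define a random bilinear form on $L^2_0(p)\times L^2(q)$ by
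\[
M(\phi,\psi)=\frac1n\sum_e\xi_e\,\phi(a_e)\psi(b_e).
\]

\begin{lemma}\label{lem:expand}
Let $1\le w\le m/8$. We can write $g^{=w}=\sum_{|S|=w}G_S(y_S)$, where the $G_S$ depend only on $g$ and satisfy $\sum_S\|G_S\|^2\le2^w\|g^{=w}\|^2$, so that the following hold. The norms of $F_S$ and $G_S$ are taken under $p^{\otimes w}$ and $q^{\otimes w}$.
\begin{enumerate}
\item[(i)] $\E_T[f^{=w}g^{=w}]=\frac{n^w}{(n)_w}\sum_S\E_\xi M^{\otimes w}(F_S,G_S)$, and $\frac{n^w}{(n)_w}\le2$.
\item[(ii)] $\|f^{=w}\|^2\le2\sum_S\|F_S\|^2$.
\item[(iii)] $\gamma_w(T)\le C^w\,\E_\xi\|M\|^w$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $\mathcal E=\sum_{|S|=w}\E[\,\cdot\mid\pi_S]$ is central, so it acts on each shape $\lambda$ as a scalar. By the branching rule, the scalar is $0$ if $\lambda_1<n-w$. Applying this with $w-1$ in place of $w$ shows that level-$w$ functions are orthogonal to all functions of fewer than $w$ positions. If $\lambda=(n-w,\nu)$, the branching rule and the hook length formula give the scalar
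\[
\binom nw\frac{\dim\nu}{\dim\lambda}=\prod_{i\le\nu_1}\Big(1+\frac{\nu'_i}{n-w-i+1}\Big)\in[1,e].
\]
Let $G_S=\E[\mathcal E^{-1}g^{=w}\mid y_S]$. These are level-$w$ functions that sum to $g^{=w}$, and
\[
\sum_S\E_T[G_S^2]=\langle\mathcal E^{-1}g^{=w},g^{=w}\rangle\le\|g^{=w}\|^2 .
\]
Since $w\le m/8$, we have $n^w\le2(n)_w$, and the law of $y_S$ lies pointwise between $2^{-w}q^{\otimes w}$ and $2q^{\otimes w}$. The same holds for $x_S$ and $p^{\otimes w}$. This gives the bound on $\sum_S\|G_S\|^2$.

The difference $f_S-F_S$ is a sum of functions of fewer than $w$ positions. Hence
\[
\E_T[f^{=w}g^{=w}]=\sum_S\E_T[f_SG_S]=\sum_S\E_T[F_SG_S].
\]
In $\E_\xi M^{\otimes w}$, tuples of distinct items have weight $n^{-w}$ and all other tuples have weight $0$. This proves (i). The last display holds equally when both functions are Alice's. Taking both to be $f$ and applying Cauchy--Schwarz proves (ii). For (iii), apply (i) with $f=f^{=w}$, in which case $\sum_S\|F_S\|^2\le2^w\langle\mathcal Ef,f\rangle\le2^we\|f\|^2$.
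\end{proof}

We now give two bounds on $\gamma_w$, one for low levels and one for high levels. Partitioning the rows and the columns into groups of four cuts a table into $4\times4$ \emph{blocks}.

\begin{lemma}\label{lem:low}
Let $T$ be a fixed table, or a random table with fixed row and column sums, entries at most $2$, and independent blocks. Let $\rho=\|\E M\|$, where the expectation is over $T$ and $\xi$. For $1\le w\le m/8$,
\[
\E\,\gamma_w(T)\le m\,C^w\big(\rho+\sqrt{w/m}\big)^w .
\]
\end{lemma}
\begin{proof}
The matrix Hoeffding inequality~\cite[Theorem 1.3]{Tro} concerns independent centred Hermitian $D\times D$ matrices with $Z_i^2\preceq A_i^2$. It states that $\Pr[\lambda_{\max}(\sum Z_i)\ge t]\le D\exp(-t^2/(8\|\sum A_i^2\|))$.

Extend $M$ to $L^2(p)\times L^2(q)$ and use the bases of normalised indicators. Then $M-\E M$ is a sum of independent centred matrices, one per item or one per block. Each has norm at most $C/m$ and is supported on at most four rows and four columns. Each row and each column meets at most $m$ of these supports. Passing to Hermitian dilations gives $\Pr[\|M-\E M\|\ge t]\le2m\exp(-mt^2/C)$. So $\E\|M-\E M\|^w\le2m(Cw/m)^{w/2}$, and Lemma~\ref{lem:expand}(iii) applies.
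\end{proof}

For a fixed regular table we have $\rho\le\|T-J\|/m$.

\begin{lemma}\label{lem:high}
If $T$ is linked, then $\gamma_w(T)\le2e^{-w/C}$ for all $w$.
\end{lemma}
\begin{proof}
We use Roichman's theorem~\cite{Roi}: there are constants $b_0>0$ and $q_0<1$ such that
\[
|\chi^\lambda(\sigma)|/\dim\lambda\le\max\{\lambda_1/n,\ \lambda'_1/n,\ q_0\}^{\,b_0|\mathrm{supp}\,\sigma|}\qquad(\sigma\in S_n,\ n>4).
\]
Let the symmetric group act on items; this action has the same isotypic components as the action on positions. The function $v=f^{=w}$ is invariant under row-preserving permutations. By Young's rule its shapes have $\lambda_1'\le m$, so the maximum above is at most $1-w/(Cn)$.

Choose $k=\lfloor n/2000\rfloor$ disjoint transpositions $\tau_i$ of items uniformly at random. Let $D=\prod_i(1+\tau_i)/2$, an orthogonal projection. Then $\E D$ is central, and expanding the product gives
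\[
\E\langle v,Dv\rangle\le\Big(\frac{1+(1-w/(Cn))^{2b_0}}2\Big)^k\|v\|^2\le e^{-w/C}\|v\|^2 .
\]
With probability at least $1/2$, no row contains more than $m/200$ of the $2k$ moved items. Since $\langle v,Dv\rangle\ge0$ always, some such outcome has $\langle v,Dv\rangle\le2e^{-w/C}\|v\|^2$.

Conjugating $D$ by a row-preserving permutation does not change $\langle v,Dv\rangle$. We use this to move each transposition between two different rows into a single column. This can be done greedily: when we reach a transposition between rows $a$ and $a'$, fewer than $m/100$ items of these rows have been used, so some shared column has both cells untouched.

Now every $\tau_i$ lies in a row, and so fixes $v$, or lies in a column, and so fixes $g$. Hence $\langle v,g\rangle=\langle Dv,g\rangle$, which is at most $\langle v,Dv\rangle^{1/2}\|g\|$ in absolute value.
\end{proof}

\section{Quantum lower bound for bipartite collision}

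We first construct the Latin square. The construction is modelled on the rotation maps of Reingold, Vadhan and Wigderson~\cite{RVW}.

\begin{lemma}\label{lem:latin}
There are $m\times m$ permutation matrices $\Gamma_1,\dots,\Gamma_m$ with sum $J$ and the following property. For every $t\in[0,m^{3/4}]^m$ with $\sum_zt_z=m$, the matrix $T(t)=\sum_zt_z\Gamma_z$ satisfies $\|T(t)-J\|/m\le m^{-1/400}$.
\end{lemma}
\begin{proof}
Index rows and columns by $\Z_{m/K}\times\Z_K$. Partition $\Z_{m/K}$ into sets $V_h=\{v_{h,k}:k\in\Z_K\}$ on which every nontrivial character has average at most $K^{-1/3}$ in absolute value. A random partition works, by Hoeffding's inequality. Choose independent uniform shifts $\sigma_{h,i},\tau_{h,j}\in\Z_K$. The \emph{symbols} are the $m$ triples $z=(h,s,s')$ with $s,s'\in\Z_K$, and $\Gamma_z$ has its ones in the cells
\[
\big((i,\,k+s+\sigma_{h,i}),\ (j,\,k+s'+\tau_{h,j})\big),\qquad i\in\Z_{m/K},\quad k\in\Z_K,\quad j=i+v_{h,k}.
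\]
Given $z$, either the row or the column determines $(i,k)$, so $\Gamma_z$ is a permutation matrix. A cell determines $(h,k)$ and then $(s,s')$, so the $\Gamma_z$ sum to $J$. The matrix $\E\Gamma_z$ has entry $K^{-2}$ where $j-i\in V_h$ and entry $0$ elsewhere. Therefore $\|\E\Gamma_z-J/m\|\le K^{-1/3}$.

Let $\Delta(t,u,v)=\sum_zt_z\,u^{\top}(\Gamma_z-\E\Gamma_z)v$. Fix sets $Z,A,B$ of symbols, rows and columns, the largest of which has size $\ell$. The count $\sum_{z\in Z}1_A^\top\Gamma_z1_B$ is a sum over triples $(h,i,j)$ with $j-i\in V_h$. Each term lies in $[0,K^2]$ and depends only on $\sigma_{h,i}$ and $\tau_{h,j}$. Any two of $h,i,j$ leave at most $K$ choices for the third. So at most $K|Z||A||B|/\ell$ triples can contribute, and each shift affects at most $K$ of them. By McDiarmid's inequality,
\[
\Pr\big[\,|\Delta(1_Z,1_A,1_B)|>K^4\sqrt{|Z||A||B|}\,\big]\le2e^{-K\ell}.
\]
There are at most $(m+1)^{3\ell}$ choices of $(Z,A,B)$ for each $\ell$, so we can fix shifts that avoid all these events.

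Sorting its entries shows that a nonnegative unit vector can be written as $\sum_ic_i1_{A_i}/\sqrt{|A_i|}$ with $\sum_i|c_i|\le\sqrt{1+\ln m}$. Splitting vectors into positive and negative parts, we get $|\Delta(t,u,v)|\le CK^4(\ln m)^{3/2}$ for all unit vectors $t,u,v$. The vectors $t$ in the statement have Euclidean norm at most $m^{7/8}$. Thus
\[
\|T(t)-J\|/m\le K^{-1/3}+CK^4(\ln m)^{3/2}m^{-1/8}\le m^{-1/400}.\qedhere
\]
\end{proof}

Call $t\in\Z_{\ge0}^m$ \emph{admissible} if its sum is $m$, its entries are at most $m^{3/4}$, and at least $m/8$ entries are nonzero. Fix a quantum protocol of cost $c\le\sqrt m$. Let $\mathrm{acc}(t)$ be the probability that it answers ``2--1'' on a random input with table $T(\sigma t)$, where $\sigma$ is a uniform permutation of the symbols.

\begin{lemma}\label{lem:poly}
Some symmetric polynomial of degree $O(1+c/\log m)$ is within $0.01$ of $\mathrm{acc}(t)$ at every admissible $t$.
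\end{lemma}
\begin{proof}
By Linial and Shraibman~\cite{LS}, even with entanglement the acceptance probability on $(x,y)$ has the form $\sum_if_i(x)g_i(y)$, with $\sum_if_i(x)^2\le4^c$ and $\sum_ig_i(y)^2\le4^c$ for all $x,y$. In particular $\sum_i\|f_i\|\|g_i\|\le4^c$. For regular $T$ define
\[
\Phi(T)=\sum_i\sum_{w\le d}\E_T[f_i^{=w}g_i^{=w}].
\]
By Lemma~\ref{lem:expand}, each summand is a combination of probabilities that at most $2d$ given positions hold given cells. Such a probability is $\prod_{a,b}(T_{ab})_{k_{ab}}/(N)_k$ with $k=\sum k_{ab}\le2d$. So $\Phi$ is a polynomial in $T$ of degree at most $2d$. By Cauchy--Schwarz, it differs from the acceptance probability by at most $4^c\max_{w>d}\gamma_w(T)$.

Let $T=T(\sigma t)$ with $t$ admissible. Lemmas~\ref{lem:low} and~\ref{lem:latin} give $\gamma_w(T)\le m^{1-w/800}$ for $w\le m^{0.9}$. For two distinct rows, each column shows two distinct symbols, and both lie in the support of $\sigma t$ with probability at least $1/70$. Each symbol affects only two columns. By the bounded differences inequality for random permutations, $T$ is therefore linked except with probability $e^{-\Omega(m)}$. When it is linked, Lemma~\ref{lem:high} gives $\gamma_w(T)\le2\exp(-m^{0.9}/C)$ for $w>m^{0.9}$. Hence $\E_\sigma\Phi(T(\sigma t))$ is the required polynomial, for a suitable $d=O(1+c/\log m)$.
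\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, quantum case]
We may assume $c\le\sqrt m$. It suffices to show that the polynomial of Lemma~\ref{lem:poly} has degree $D=\Omega(m^{1/3})$. We adapt the argument of Kutin~\cite{Kut}, checking that it uses only admissible points. It relies on Paturi's theorem~\cite{Pat,AS} in the following form. Suppose $|h|\le3$ on $\{0,1,\dots,\ell\}$, and $|h(\zeta)-h(i)|\ge0.1$ for a real $\zeta\in[0,\ell]$ and an integer $i\in[0,\ell]$ with $|\zeta-i|\le1$. Then $\deg h=\Omega(\sqrt{(\zeta+1)(\ell-\zeta+1)})$.

Consider vectors $t$ with $L/a$ entries equal to $a$, another $(m-L)/b$ entries equal to $b$, and zeros elsewhere. The $k$-th power sum of $t$ is $La^{k-1}+(m-L)b^{k-1}$. So our symmetric polynomial becomes a polynomial $\varphi(L,a,b)$ of degree at most $D$. If $b\in\{1,2\}$, $a\le m^{2/3}$, and $L\le3m/4$ is a multiple of $2a$, then $t$ is admissible and $|\varphi(L,a,b)|\le1.01$.

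Correctness gives $\varphi(m/2,1,1)\le0.35$ and $\varphi(m/2,2,2)\ge0.65$. Since $\varphi(m/2,1,2)=\varphi(m/2,2,1)$, some $b\in\{1,2\}$ has $|\varphi(m/2,2,b)-\varphi(m/2,1,b)|\ge0.15$. There are two cases.
\begin{itemize}
\item Suppose $|\varphi(m/2,a,b)|\le3$ for all positive integers $a\le m^{2/3}$. Paturi's theorem for $h(i)=\varphi(m/2,i+1,b)$ gives $D=\Omega(m^{1/3})$.
\item Otherwise, take an $a$ for which this fails. Paturi's theorem for $h(i)=\varphi(2ai,a,b)$, with $\ell=\lfloor3m/(8a)\rfloor$ and $\zeta=m/(4a)$, gives $D=\Omega(m/a)=\Omega(m^{1/3})$.
\end{itemize}
Thus $c=\Omega(m^{1/3}\log m)=\Omega(N^{1/6}\log N)$.
\end{proof}

\section{Randomised lower bound for bipartite collision}

In this section we set
\[
r=m^{\delta},\qquad d=\lfloor\sqrt m/10\rfloor,\qquad c=\sqrt m\ln m,
\]
where $\delta>0$ is a small constant chosen at the end. The constants $C$ do not depend on $\delta$.

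Let $\mu_1$ be the uniform distribution on 1--1 inputs, whose table is $J$. A \emph{random block} is twice a uniformly random $4\times4$ zero-one matrix with all row and column sums $2$. To define $\mu_2$, partition the rows and the columns into groups of four uniformly at random. Fill the table with independent random blocks, and draw a random input with this table. Such an input is 2--1.

\begin{theorem}\label{thm:corr}
Every rectangle $R$ satisfies $\mu_2(R)\ge0.9\,\mu_1(R)-r^{-d/4}$.
\end{theorem}

This implies the randomised case of Theorem~\ref{thm:main}. Indeed, a protocol of cost $\ell$ yields a deterministic protocol with error at most $1/3$ under $(\mu_1+\mu_2)/2$. The set $Z$ on which it answers ``1--1'' is a disjoint union of at most $2^\ell$ rectangles, and
\[
1/3\le\mu_1(Z)-\mu_2(Z)\le0.1+2^\ell r^{-d/4}.
\]
Hence $\ell=\Omega(d\log r)=\Omega(N^{1/4}\log N)$.

\subsection{Reduction to global rectangles}

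\begin{definition}[Global function]
A function $f$ on $X$, or on the product space $([m]^n,p^{\otimes n})$, is \emph{global} if $0\le f\le e^c$ and $\E[f\mid x_S=a]\le r^{|S|}$ for all $S$ and $a$. This includes the condition $\E f\le1$, for $S=\emptyset$.
\end{definition}

If $f$ is global and $h\ge0$ depends only on $x_S$, then $\E[fh]\le r^{|S|}\E h$. The main work is to prove the following lemma.

\begin{lemma}\label{lem:global}
Let $T$ be a random table with fixed row and column sums in $[m-d,m]$, entries at most $2$, and independent blocks. Suppose that, apart from at most $d$ exceptional blocks, either every block is all-ones or every block is a random block. If $f$ and $g$ are global with mean $1$, then $\E\,\E_T[fg]=1+o(1)$, uniformly in all these data.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
We partition $R$ along a tree. A node fixes the values $x_I,y_I$ on a set $I$ of positions, and has a rectangle $A\times B\subseteq X\times Y$ on the other positions. Here $X$ and $Y$ are the sets of completions in which every label occurs $m$ times in total. Let $\alpha$ and $\beta$ be the densities of $A$ in $X$ and of $B$ in $Y$. The root has $I=\emptyset$. A node is a leaf if one of the following holds.
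\begin{enumerate}
\item[(a)] Two fixed positions hold the same cell.
\item[(b)] $|I|>d$ or $\alpha\beta<e^{-c}$.
\item[(c)] Both $1_A/\alpha$ and $1_B/\beta$ are global.
\end{enumerate}
At any other node, one of the sets, say $A$, has density $\alpha'>r^{|S|}\alpha$ inside some restriction $x_S=a$ with $S\ne\emptyset$. We create one child by deleting this restriction from $A$. We create one more child for each possible value $b$ of $y_S$, by fixing $x_S=a$ and $y_S=b$. This process terminates.

Let $Q$ be the probability of $x_I,y_I$ when $x$ and $y$ are independent uniform strings with all label counts $m$. Define the potential
\[
\Psi=Q\,(\alpha\beta)^{1/4}\,r^{|I|/2}.
\]
Suppose a step deletes a fraction $\eta=\Pr[x_S=a]\,\alpha'/\alpha$ of $A$. The first child has potential $\Psi(1-\eta)^{1/4}\le\Psi(1-\eta/4)$. By concavity in $\beta$, the other children have total potential at most
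\[
\Psi\Pr[x_S=a]\,(\alpha'/\alpha)^{1/4}r^{|S|/2}=\Psi\eta\,(\alpha/\alpha')^{3/4}r^{|S|/2}\le\Psi\eta\,r^{-1/4}\le\Psi\eta/4 .
\]
So the potentials of the leaves sum to at most $1$.

Leaves of type (a) have $\mu_1$-measure zero. At any other leaf, with $t=|I|$, we have $\mu_1(x_I,y_I)=1/(N)_t\le e^{2t}Q$, because $(m)_s\ge(m/e)^s$ for $s\le m$. The leaf therefore has $\mu_1$-measure at most
\[
e^{2t}Q\min\{\alpha,\beta\}\le\Psi\,(e^2/\sqrt r)^t(\alpha\beta)^{1/4}.
\]
It follows that leaves of type (b) have total $\mu_1$-measure at most $r^{-d/4}$.

Consider a remaining leaf. Under $\mu_1$, conditioned on $x_I,y_I$, the table of the other positions is $J$ minus the fixed items. By Lemma~\ref{lem:global}, the leaf has $\mu_1$-measure $(1+o(1))\alpha\beta/(N)_t$.

Under $\mu_2$, the fixed cells lie in distinct blocks except with probability $\binom d2\frac3{m-1}\le0.02$. Fix row and column partitions for which they do. The values $x_I,y_I$ then have probability $2^{-t}\cdot2^t/(N)_t$. Conditioning on them changes only the $t$ blocks that contain a fixed cell, and leaves all blocks independent. By Lemma~\ref{lem:global}, the leaf has $\mu_2$-measure at least $(0.98-o(1))\alpha\beta/(N)_t$. Summing over the leaves proves the theorem.
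\end{proof}

\subsection{Level inequalities}

We first work on the product space $([m]^n,p^{\otimes n})$. For a function $\phi$ there, let $\Phi_S=\Pi^{\otimes w}\E[\phi\mid x_S=\cdot\,]$ be its Efron--Stein component on $S$. For a tuple $\jj$ of $w$ distinct positions, $\Phi_\jj$ denotes this component with its arguments in the order given by $\jj$. We call the indices $1,\dots,w$ \emph{slots}.

We use Bonami's inequality~\cite{OD}: a polynomial $H$ of degree $D$ in independent uniform signs, with values in a Hilbert space, satisfies $\|H\|_P\le P^{D/2}\|H\|_2$ for all $P\ge1$.

\begin{lemma}[Symmetrisation]\label{lem:sym}
For every global $\phi$ there is a global $\psi$ with the following property. Let $h(z)=\sum_\jj h_\jj(z_\jj)$, where each $h_\jj$ is degenerate in $w$ variables. For $\varepsilon\in\{\pm1\}^n$ let $H_z(\varepsilon)=\sum_\jj h_\jj(z_\jj)\prod_{j\in\jj}\varepsilon_j$. Then for all $P\ge2$,
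\[
|\E[\phi h]|\le2^{w+1}e^{c/P}\,\E_z\big[\psi(z)\|H_z\|_P\big].
\]
\end{lemma}
\begin{proof}
Draw $z\sim p^{\otimes n}$ and uniform signs $\varepsilon$ independently. Set $x_j=z_j$ if $\varepsilon_j=1$, and draw $x_j\sim p$ afresh otherwise. Degeneracy gives $\E[H_z(\varepsilon)\mid x]=2^{-w}h(x)$. Let $\bar\phi(z)=\E[\phi(x)\mid z]$. This function is global, because $\E[\bar\phi\mid z_S]$ is an average of values of $\E[\phi\mid x_S]$. H\"older's inequality and the bound $\phi\le e^c$ give
\[
|\E[\phi(x)H_z(\varepsilon)\mid z]|\le e^{c/P}\bar\phi(z)^{1-1/P}\|H_z\|_P .
\]
Take $\psi=(1+\bar\phi)/2$.
\end{proof}

The next lemma is a form of the inequality of~\cite{KLM}. We include the short proof.

\begin{lemma}\label{lem:level}
If $\phi$ is global and $1\le w\le c$, then $\sum_{|S|=w}\|\Phi_S\|^2\le(Crc/w)^w$.
\end{lemma}
\begin{proof}
The sum is $W=\E[\phi h]$ for $h=\sum_S\Phi_S$. Globalness gives $\E[\psi\|H_z\|_2^2]\le r^wW$. Lemma~\ref{lem:sym} with $P=2c/w$ and Bonami's inequality now give $W\le2^{w+1}(eP)^{w/2}(r^wW)^{1/2}$.
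\end{proof}

For the refinement, fix a partition of the labels into $K$ \emph{classes}, each of probability at most $C/K$.

\begin{definition}[Diagonal kernel]
A degenerate function $\theta\colon[m]^2\to\mathbb R$ is \emph{diagonal} if it vanishes unless both arguments lie in the same class, and
\[
|\theta|\le C\sqrt m,\qquad\E|\theta|\le C/\sqrt m,\qquad\E[\theta^2\mid\text{either argument}]\le C .
\]
\end{definition}

From now on, $L$ denotes any factor of the form $(Crw)^{Cw}$.

\begin{lemma}\label{lem:diag}
Let $\phi$ be global, let $1\le w=2k+s\le c$, and let $\Theta=\theta_1\otimes\dots\otimes\theta_k$ be a product of diagonal kernels. Define $\alpha_\jj(b)=\E_{a\sim p^{\otimes2k}}[\Theta(a)\Phi_\jj(a,b)]$ for $b\in[m]^s$. Then
\[
W:=\sum_\jj\|\alpha_\jj\|^2\le L\,c^wK^{(4s-k)/3}.
\]
\end{lemma}
\begin{proof}
The functions $h_\jj=\Theta\otimes\alpha_\jj$ are degenerate, and $W=\E[\phi h]$ for $h=\sum_\jj h_\jj$. The first $2k$ slots form $k$ \emph{pairs}, and we call the last $s$ slots \emph{free}. For $V\in[K]^k$, let $h_{\jj,V}$ be $h_\jj$ times the indicator that, for every $i$, pair $i$ takes labels in class $V_i$. Put
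\[
\Xi_V(z)=\sum_\jj h_{\jj,V}(z_\jj)^2 .
\]
Let $P$ be an even integer in $[c,c+2]$. We will prove two estimates:
\begin{align}
\|H_z\|_P&\le L\,c^{w/2}K^s\max_V\Xi_V(z)^{1/2}&&\text{for all }z,\label{eq:one}\\
\E[\Xi_V\mid z_S]&\le L\,c^wK^{-k}&&\text{for all }V\text{, all }|S|=w\text{ and all }z_S.\label{eq:two}
\end{align}
These suffice. Conditioning on $z_\jj$ and using~\eqref{eq:two},
\[
\sum_V\E\,\Xi_V^2=\sum_{V,\jj}\E[h_{\jj,V}^2\,\Xi_V]\le Lc^wK^{-k}\sum_\jj\|h_\jj\|^2\le Lc^wK^{-k}W.
\]
Each $\Xi_V^2$ is a sum of nonnegative functions of at most $2w$ positions, so $\E[\psi\,\Xi_V^2]\le r^{2w}\E\,\Xi_V^2$. Lemma~\ref{lem:sym} and~\eqref{eq:one} then give
\[
W\le Lc^{w/2}K^s\Big(\sum_V\E[\psi\,\Xi_V^2]\Big)^{1/4}\le Lc^{w/2}K^s\big(c^wK^{-k}W\big)^{1/4},
\]
which rearranges to the claim.

\medskip\noindent\emph{Proof of~\eqref{eq:one}.}
Fix $z$, and assign the sign $\varepsilon_j$ to the class of $z_j$. Write $H_z=\sum H_{V,V'}$ according to the classes $V\in[K]^k$ of the pairs and $V'\in[K]^s$ of the free slots. By Cauchy--Schwarz, $\|H_{V,V'}\|_2\le\Lambda:=\max_V(w!\,\Xi_V(z))^{1/2}$.

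Expand $\E H_z^P$ and consider one product of $P$ such pieces. Suppose it places, in total, $\ell_v$ pairs and $\ell_v'$ free slots in class $v$. Then $u_v\le\min\{P,\ell_v+\ell_v'\}$ of its factors involve that class, and their degrees in that class sum to $2\ell_v+\ell_v'$.

Integrate out the classes one at a time. For class $v$, apply H\"older's inequality with exponent $u_v$ to the factors that involve it, and then Bonami's inequality. This replaces each such factor by its $L^2$ norm over the signs of class $v$. That is the norm of a Hilbert-valued polynomial in the remaining signs, so the step can be repeated. The expectation of the product is thus at most
\[
\Lambda^P\prod_vu_v^{\ell_v+\ell_v'/2}\le\Lambda^PP^{sP/2}e^{wP}\prod_v\ell_v!\,,
\]
where we used $u^\ell\le e^u\ell!$. There are at most $2^{kP+K}$ vectors $(\ell_v)$. Each arises from $(kP)!/\prod_v\ell_v!$ placements of the pairs and $K^{sP}$ placements of the free slots. Summing, and using $K\le P$, we get
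\[
\|H_z\|_P\le\Lambda\,P^{s/2}e^w\,2^{k+1}(kP)^kK^s .
\]
This proves~\eqref{eq:one}.

\medskip\noindent\emph{Proof of~\eqref{eq:two}.}
Group the tuples $\jj$ by the set $U$ of slots that hold positions from $S$, and by which positions these are. There are at most $(w+1)^w$ groups, so it suffices to treat one. Let $k_0$ be the number of pairs with no slot in $U$, and $k_2$ the number with both slots in $U$. The bounds on diagonal kernels and on class probabilities give
\begin{equation}\label{eq:a}
\E[h_{\jj,V}^2\mid z_S]\le C^kK^{-k_0}m^{k_2}\,\E[\alpha_\jj^2\mid z_S].
\end{equation}

Let $B^2=\max_{u\in[m]^U}\sum_\jj\|\Phi_\jj(u,\cdot)\|^2$, where the sum is over the group. Expand $\Pi=I-\E$ in the slots of $U$. This writes $\Phi_\jj(u,\cdot)$ as a signed sum of Efron--Stein components of order $w-|U|$ of $2^{|U|}$ functions. These functions are obtained from $\phi$ by fixing or averaging the positions in those slots, so they do not depend on $\jj$ within the group. Each is global after division by $r^{|U|}$. By Lemma~\ref{lem:level}, or trivially if $|U|=w$, we get $B^2\le Lc^{w-|U|}$.

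In the definition of $\alpha_\jj$, average last over the variables $a_U$ in the paired slots of $U$. Cauchy--Schwarz in the other variables of $a$, followed by the triangle inequality, gives
\begin{equation}\label{eq:b}
\Big(\sum_\jj\E[\alpha_\jj^2\mid z_S]\Big)^{1/2}\le B\,\E_{a_U}\|\Theta(a_U,\cdot)\|\le B\,C^km^{-k_2/2}.
\end{equation}
By~\eqref{eq:a} and~\eqref{eq:b}, the group contributes at most $LK^{-k_0}c^{w-|U|}$. Since $|U|\ge k-k_0$ and $c\ge K$, this proves~\eqref{eq:two}.
\end{proof}

Both inequalities transfer to strings with prescribed label counts.

\begin{lemma}\label{lem:transfer}
If $f$ is global on $X$, then Lemmas~\ref{lem:level} and~\ref{lem:diag} hold with its components $F_S$ in place of $\Phi_S$. In particular, $\|f^{=w}\|^2\le(Crc/w)^w$ for $1\le w\le c$.
\end{lemma}
\begin{proof}
Given $z\in[m]^n$, choose a uniform subset $U\subseteq[n]$. If some string of $X$ agrees with $z$ on $U$, declare \emph{success} and choose such a string $x$ uniformly. Let $\phi(z)=\E[1_{\text{success}}f(x)\mid z]$.

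Now draw $z\sim p^{\otimes n}$ and condition on $z_S$, on $U\cap S$ and on success. The law of $x$ is invariant under permutations that fix $S$ pointwise, so $x$ is uniform given $x_S$. Hence $\E[\phi\mid z_S]\le r^{|S|}$, and $\phi$ is global.

Let $|S|=w\le c$. The cases with $S\not\subseteq U$ contribute to $\E[\phi\mid z_S=a]$ terms that ignore some coordinate of $a$, and $\Pi^{\otimes w}$ removes them. The case $S\subseteq U$ contributes $2^{-w}(1-\eta_a)f_S(a)$, where $\eta_a$ is the conditional failure probability. Outside $S$, the expected count of each label in $z_U$ is at most half its row sum. So Chernoff's bound gives $\eta_a\le e^{-\Omega(m)}$, and therefore $\|F_S-2^w\Phi_S\|\le e^{c}e^{-\Omega(m)}$.

There are only $n^w=e^{o(m)}$ tuples, so these errors are negligible. The factor $2^w$ is absorbed into the constants. The last statement follows from Lemma~\ref{lem:expand}(ii).
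\end{proof}

\subsection{Proof of Lemma~\ref{lem:global}}

We must show that the levels $w\ge1$ contribute $o(1)$ in total. Note that $\|f\|\|g\|\le e^c$.

We first bound $\rho=\|\E M\|$. We have $\E T=J+E$, where $E$ has entries in $[-1,1]$ and is supported on the exceptional blocks. Since $\|E\|\le4\sqrt d$, this part contributes at most $C\sqrt d/m$ to $\rho$. The row sums $n_a$ satisfy $\sum_a(m-n_a)\le16d$. So for $\phi\in L^2_0(p)$,
\[
\Big|\sum_a\phi(a)\Big|=\Big|\sum_a\phi(a)(1-n_a/m)\Big|\le Cd\,m^{-1/2}\|\phi\|,
\]
and $J$ contributes at most $Cd\,m^{-3/2}$. Thus $\rho\le Cm^{-3/4}$.

\paragraph{Levels $w>m^{0.9}$}
Fix two rows. For at least $m/4-d$ groups of columns, neither row meets an exceptional block. In each of these groups, independently, the rows share a column with probability at least $1/6$. So $T$ is linked except with probability $e^{-\Omega(m)}$. By Lemma~\ref{lem:high}, these levels contribute at most $e^c(2\exp(-m^{0.9}/C)+e^{-\Omega(m)})=o(1)$.

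\paragraph{Levels $r^3<w\le m^{0.9}$}
Lemma~\ref{lem:low} gives $\E\gamma_w\le m(Cw/m)^{w/2}$. If $w\le c$, Lemma~\ref{lem:transfer} bounds the contribution of level $w$ by $m(Cr\ln m/\sqrt w)^w$. If $w>c$, the contribution is at most $e^cm(Cm^{-1/20})^w$. Both bounds are at most $m2^{-w}$, and these sum to $o(1)$.

\paragraph{Levels $1\le w\le r^3$}
We use Lemma~\ref{lem:expand}(i) and the moment--cumulant formula
\[
\E M^{\otimes w}=\sum_{\mathcal P}\bigotimes_{B\in\mathcal P}\cC_{|B|}.
\]
Here $\mathcal P$ ranges over the set partitions of $[w]$. The $i$-th cumulant tensor $\cC_i$ of $M$ is viewed as a bilinear form on $L^2_0(p)^{\otimes i}\times L^2(q)^{\otimes i}$. We already know that $\|\cC_1\|=\rho\le Cm^{-3/4}$.

The total weight $\sum\xi_e$ of a cell has modulus at most $4$. So a joint cumulant of $i$ cell weights has modulus at most $(4i)^i$. By independence, it vanishes unless all the cells lie in one block. Therefore
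\[
|\cC_i(F,G)|\le\Big(\frac{4i}n\Big)^i\sum_a|F(a)|\sum_b|G(b)|,
\]
where $a$ and $b$ range over the tuples contained in a single group of four. There are at most $4^im$ such tuples, so Cauchy--Schwarz gives $\|\cC_i\|\le(Ci)^im^{1-i}$. For $i\ge3$ this is at most $(Cw\,m^{-2/3})^i$.

It remains to examine $\cC_2$. Replace the cumulants in the exceptional blocks by those of the other blocks. This changes $\cC_2$ by at most $Cd/m^2$ in norm. Write $v_1,\dots,v_4$ for the rows of a group $v$. All blocks now have the same coefficients, so the new form is a sum of $16$ terms
\[
n^{-2}\Big(\sum_vF(v_i,v_{i'})\Big)\lambda_{ii'}(G),\qquad i,i'\in[4],
\]
where the $\lambda_{ii'}$ are linear functionals of norm at most $Cm^{3/2}$.

We have $\sum_vF(v_i,v_{i'})=m^{3/2}\langle\kappa,F\rangle$, where $\kappa$ is supported on the pairs $(v_i,v_{i'})$ and $|\kappa|\le C\sqrt m$. Take $K$ classes of equal size, each a union of row groups. Let $\mathsf P$ be conditional expectation given the class, and set $\theta=(I-\mathsf P)^{\otimes2}\kappa$. The difference $\theta-\kappa$ is supported on same-class pairs and is bounded by $CK/\sqrt m$. Hence $\theta$ is diagonal and $\|\theta-\kappa\|\le C\sqrt{K/m}$. Altogether,
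\[
\cC_2(F,G)=\frac1m\sum_{i=1}^{16}\langle\theta_i,F\rangle\,\lambda_i(G)+\cC_2'(F,G),
\]
where the $\theta_i$ are diagonal, $\|\lambda_i\|\le C$, and $\|\cC_2'\|\le Cm^{-4/3}$.

Thus $\E M^{\otimes w}$ is a sum of at most $(Cw)^w$ terms of the following kind. Some $k$ pairs of slots carry factors $m^{-1}\theta_i\otimes\lambda_i$. The remaining $s=w-2k$ slots carry a form of norm at most $(Cw\,m^{-2/3})^s$.

Fix one such term, evaluate it on $(F_S,G_S)$, and sum over $S$ using Cauchy--Schwarz. Lemmas~\ref{lem:expand} and~\ref{lem:transfer} give $\sum_S\|G_S\|^2\le(Crc)^w$. On Alice's side we apply Lemma~\ref{lem:diag}, through Lemma~\ref{lem:transfer}. The term contributes at most
\[
L\,m^{-k-2s/3}\,c^wK^{(4s-k)/6}\le L\,m^{-s/6}K^{(4s-k)/6}\le L\,K^{-w/12},
\]
where we used $c\le r\sqrt m$ and $m\ge K^{10}$.

For $w\le r^3$, the product of $L$ and the number of terms is at most $r^{Cw}$. Choose $\delta$ so small that $r^C\le K^{1/24}$ and $r^3\le c$. These levels then contribute at most $2\sum_{w\ge1}K^{-w/24}=o(1)$. This proves Lemma~\ref{lem:global} and completes the proof of Theorem~\ref{thm:main}.\qed

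\section{Bounds for bipartite pigeonhole}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
For the lower bounds we use the decision-to-search reduction of G\"o\"os and Jain~\cite{GJ}. Given an input to $\BiCol_N$, the players append one copy of every pair in $[m]^2$ and shuffle the list using shared randomness. They run the search protocol and verify its output with $O(\log N)$ bits. They answer ``2--1'' if it is a collision between two original entries.

This never happens on a 1--1 input. On a 2--1 input, every collision lies in a triple of equal entries. Given the shuffled list, the appended entry is uniform within this triple. So the answer is ``2--1'' with probability at least $\frac23\cdot\frac13$. A constant number of repetitions solves $\BiCol_N$, and Theorem~\ref{thm:main} applies in both models.

For the upper bounds, Alice selects $2m$ positions that carry the same label. Bob's labels at these positions contain at least $m/2$ disjoint equal pairs. A random sample of $O(\sqrt m)$ of the positions contains one of these pairs with constant probability. In the quantum case, Alice first queries a random sample of size $\lceil m^{1/3}\rceil$. With constant probability, $\Omega(m^{1/3})$ unsampled positions collide with a sampled one, and Grover search finds one using $O(m^{1/3})$ queries, as in~\cite{BHT}. Each query costs $O(\log N)$, and repetition reduces the error to $1/3$.
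\end{proof}

\begin{thebibliography}{GLMWZ16}\small

\bibitem[AS04]{AS} S. Aaronson and Y. Shi. Quantum lower bounds for the collision and the element distinctness problems. \emph{J. ACM}, 51(4):595--605, 2004.

\bibitem[BCW98]{BCW} H. Buhrman, R. Cleve, and A. Wigderson. Quantum vs.\ classical communication and computation. In \emph{STOC}, 1998.

\bibitem[BHT98]{BHT} G. Brassard, P. H{\o}yer, and A. Tapp. Quantum cryptanalysis of hash and claw-free functions. In \emph{LATIN}, 1998.

\bibitem[Bou80]{Bou} J. Bourgain. Walsh subspaces of $L^p$-product spaces. \emph{S\'eminaire d'Analyse Fonctionnelle}, 1979--1980.

\bibitem[BW25]{BW} P. Beame and M. Whitmeyer. Multiparty communication complexity of collision-finding and cutting planes proofs of concise pigeonhole principles. In \emph{ICALP}, 2025.

\bibitem[GJ22]{GJ} M. G\"o\"os and S. Jain. Communication complexity of Collision. In \emph{APPROX/RANDOM}, 2022. arXiv:2208.00029.

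\bibitem[GLMWZ16]{GLMWZ} M. G\"o\"os, S. Lovett, R. Meka, T. Watson, and D. Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J. Comput.}, 45(5), 2016.

\bibitem[GLYZ26]{GLYZ} M. Gao, C. Liu, G. Yang, and T. Zhang. Quantum communication lower bounds for search problems via matrix discrepancy. arXiv:2607.08517, 2026.

\bibitem[Hop24]{Hop} M. Hopkins. Hypercontractivity on HDX II: Symmetrization and $q$-norms. arXiv:2408.16687, 2024.

\bibitem[IR21]{IR} D. Itsykson and A. Riazanov. Proof complexity of natural formulas via communication arguments. In \emph{CCC}, 2021.

\bibitem[KLM23]{KLM} N. Keller, N. Lifshitz, and O. Marcus. Sharp hypercontractivity for global functions. arXiv:2307.01356, 2023.

\bibitem[Kut05]{Kut} S. Kutin. Quantum lower bound for the collision problem with small range. \emph{Theory of Computing}, 1:29--36, 2005.

\bibitem[LS09]{LS} N. Linial and A. Shraibman. Lower bounds in communication complexity based on factorization norms. \emph{Random Structures \& Algorithms}, 34(3), 2009.

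\bibitem[O'D14]{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[Pat92]{Pat} R. Paturi. On the degree of polynomials that approximate symmetric Boolean functions. In \emph{STOC}, 1992.

\bibitem[Raz03]{Raz} A. Razborov. Quantum communication complexity of symmetric predicates. \emph{Izvestiya: Mathematics}, 67(1), 2003.

\bibitem[Roi96]{Roi} Y. Roichman. Upper bound on the characters of the symmetric groups. \emph{Invent. Math.}, 125, 1996.

\bibitem[RVW02]{RVW} O. Reingold, S. Vadhan, and A. Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders. \emph{Ann. of Math.}, 155(1), 2002.

\bibitem[Sag01]{Sag} B. Sagan. \emph{The Symmetric Group}. Springer, second edition, 2001.

\bibitem[She11]{She} A. Sherstov. The pattern matrix method. \emph{SIAM J. Comput.}, 40(6):1969--2000, 2011.

\bibitem[Tro12]{Tro} J. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12(4), 2012.

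\bibitem[YZ24]{YZ} G. Yang and J. Zhang. Communication lower bounds for collision problems via density increment arguments. In \emph{STOC}, 2024. ECCC TR23-159.

\bibitem[Zha21]{Zha} Y. Zhao. \emph{Generalizations and Applications of Hypercontractivity and Small-Set Expansion}. PhD thesis, Carnegie Mellon University, 2021.

\end{thebibliography}
\end{document}
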